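\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Confdim}{\operatorname{Confdim}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Hyperbolic groups with higher property (T)]{Partite expanders without short cycles and hyperbolic groups with higher property (T)}
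\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq 2$ we construct a torsion-free hyperbolic group of cohomological dimension $n$ whose cohomology vanishes in all degrees $0<j<n$ for every unitary representation. Hence hyperbolic groups can have higher property (T) up to any prescribed degree. The vanishing can also be arranged for any given uniformly curved Banach space. The groups are fundamental groups of finite partite complexes that have expanding links and no short induced cycles. These complexes form new families of bounded degree high dimensional expanders.
\end{abstract}

\maketitle

\section{Introduction}

Kazhdan's property (T) for a countable group is equivalent to the vanishing of its first cohomology with unitary coefficients, and it is natural to ask for the same vanishing in higher degrees. Following Bader and Sauer \cite{BS}, a group $\Gamma$ has \emph{property $[T_m]$} if $H^j(\Gamma,\pi)=0$ for every $1\leq j\leq m$ and every unitary representation $\pi$. The standard examples are of higher rank: lattices in simple groups over local fields and groups acting on buildings \cite{Gar,BSw,DJ,BS}. See \cite{BBBS,Mar} for recent developments.

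This paper is concerned with higher property (T) in negative curvature. Hyperbolic groups with property (T) are abundant, but the usual ways of producing them stop in degree $1$. A random group of density $0<d<\frac12$ has an aspherical presentation with more relators than generators, so its second Betti number is positive. Property $[T_2]$ does not pass to quotients \cite{FF}, so it is not inherited in small cancellation constructions. The hyperbolic Coxeter groups of large dimension \cite{JS1,Osa} do not even have property (T). To our knowledge, the only infinite hyperbolic groups known to have $[T_2]$ come from cocompact lattices in $F_4^{(-20)}$, which have $[T_3]$ \cite{BS}, and none was known to have $[T_4]$. This leaves the following problem.

\begin{question}\label{question}
Is there, for every $m$, an infinite hyperbolic group with property $[T_m]$?
\end{question}

We answer this question affirmatively (Theorem \ref{main intro}). There are two ingredients: a vanishing criterion for partite complexes (Theorem \ref{criterion intro}), and a construction of partite complexes that satisfy this criterion and are negatively curved (Theorem \ref{complex intro}). The second ingredient is the main contribution.

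\subsection{Vanishing of cohomology for groups acting on partite complexes}

Garland's method \cite{Gar,BSw} derives the vanishing of cohomology from spectral gaps of links. For a group whose fundamental domain is a single simplex, Dymara and Januszkiewicz \cite{DJ} recast it in terms of angles between the spaces of vectors fixed by the stabilizers of faces. Oppenheim \cite{OppRobust,OppVan} extended this to Banach spaces, using angles between projections.

Our starting point is the idea of Oppenheim's paper \cite{OppZuk}. For a partite complex, the projections can be defined by the coloring instead of by subgroups: one averages an equivariant function on the top dimensional simplices over the simplices that differ in the vertex of color $i$. The angle between two such projections is bounded by the quantities $\lambda^{\E}_\tau$, the norms of the non-trivial parts of the $\E$-valued random walks on the one-dimensional links $X_\tau$ (see \S\ref{partite subsec}). In \cite{OppZuk} this is used to obtain fixed points. We use the same projections in all degrees.

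\begin{theorem}[see Theorem \ref{criterion} for the precise hypotheses]\label{criterion intro}
For every $n\geq2$ there is $\gamma_n>0$ with the following property. Let $\Gamma$ act freely and cocompactly, preserving colors, on a contractible partite $n$-dimensional complex whose links are finite and gallery connected. If $\E$ is a Banach space and $\lambda^{\E}_\tau\leq\gamma_n$ for every one-dimensional link, then $H^j(\Gamma,\pi)=0$ for $0<j<n$ and every isometric representation $\pi$ on $\E$.
\end{theorem}

For Hilbert spaces this follows from \cite{BSw,OppTrickle}, and for a simplex as fundamental domain it is essentially contained in \cite{OppVan}. We include a short direct proof. What matters for us is that the hypothesis involves only \emph{pairs} of colors. The structure carried by three or more colors can be as complicated as we like, and we use this freedom to create negative curvature.

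\subsection{Hyperbolic groups with higher property (T)}

A simplicial complex is \emph{$k$-large} if it is flag and has no induced cycle of length $\ell$ with $4\leq \ell<k$. Januszkiewicz and \'Swi\k{a}tkowski \cite{JS2} proved that a finite $7$-large complex is aspherical and has a hyperbolic fundamental group. They also constructed such complexes in every dimension; see \cite{Hag,ABJLMS} as well. These constructions rest on retractions and unfoldings, which play the role of reflections, and they do not provide expanding links.

In dimension $2$, negative curvature and expansion are easy to combine, because there are expander graphs of large girth; see \cite{CCKW} for explicit groups. In dimension $n\geq3$ there is a real obstacle. A vertex link has to be a \emph{finite} $(n-1)$-dimensional example without short loops. An inductive construction therefore calls for deep finite quotients of hyperbolic Kazhdan groups, and these are not available in general. We construct the finite complexes directly.

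\begin{theorem}[see Theorem \ref{complex thm} and Corollary \ref{hdx}]\label{complex intro}
For every $n\geq2$, $k\geq7$ and $\lambda>0$ there is an infinite family of finite, connected, partite, $k$-large complexes of dimension $n$ and of uniformly bounded degree, in which the complex and all its links of positive dimension are one-sided $\lambda$-spectral expanders.
\end{theorem}

Together with Theorem \ref{criterion intro}, this answers Question \ref{question}.

\begin{theorem}[see Theorem \ref{main} for a more detailed version]\label{main intro}
Let $n\geq2$ and let $\E$ be a uniformly curved Banach space. There is a torsion-free hyperbolic group $\Gamma$, the fundamental group of a finite locally $\mathrm{CAT}(-1)$ complex of dimension $n$, such that $H^n(\Gamma,\mathbb C)\neq0$ and
$$H^j(\Gamma,\pi)=0\qquad (0<j<n)$$
for every unitary representation $\pi$ and every isometric representation $\pi$ on $\E$. In particular, $\Gamma$ has property $[T_{n-1}]$.
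\end{theorem}

The range of degrees is optimal for a group of dimension $n$. The dependence of $\Gamma$ on $\E$ cannot be removed, because every hyperbolic group acts properly on $\ell^q$ for large $q$ \cite{Bou}. Our groups depend on a prime $p$, and the range of exponents that we obtain is sharp up to a constant factor.

\begin{corollary}\label{confdim intro}
For every $n\geq2$ there are constants $a,b>0$ and torsion-free hyperbolic groups $\Gamma_p$ of cohomological dimension $n$, indexed by the large primes, such that:
\begin{enumerate}
\item $H^j(\Gamma_p,\pi)=0$ for $0<j<n$ and every isometric representation $\pi$ on an $L^q$ space with $q>1$ and $\max\{q,\frac{q}{q-1}\}\leq a\log p$.
\item The Ahlfors regular conformal dimension of the boundary satisfies
$$a\log p\leq\Confdim(\partial_\infty\Gamma_p)\leq b\log p .$$
\end{enumerate}
\end{corollary}

The complexes of Theorem \ref{complex intro} are coset complexes of finite groups generated by $n+1$ copies of $\mathbb Z/p$, one for each color. The coordinates on such a group are indexed by colored rooted trees, and a connected subtree that uses $j$ colors may have at most $c_j$ nodes, where $c_1\ll c_2\ll\cdots$. Two colors generate a group of nilpotency class at most $c_2$. Since $c_2$ does not depend on $p$, the one-dimensional links are expanders for large $p$. To exclude a short cycle, we detect each of its corners by a tree, and graft these trees into one tree that detects the whole cycle. The rapid growth of $c_j$ ensures that the grafted tree is still one of the coordinates.

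Several ideas here are borrowed. The functions attached to trees are the elementary weights of Butcher \cite{But}. Grafting is a polynomial substitute for the unfoldings of \cite{JS2,ABJLMS}. In rank two the construction is in the spirit of the graphs of Lazebnik and Ustimenko \cite{LU}. Coset complexes were used to build high dimensional expanders by Kaufman and Oppenheim \cite{KO}, and triangular polynomial automorphisms were used to build Kazhdan groups by Caprace and Kassabov \cite{CK}.

\subsection{Organization}
Section \ref{prelim sec} fixes notation and states the results that we quote. The vanishing criterion is proved in Section \ref{criterion sec}. The complexes are constructed in Section \ref{construction sec}, which does not depend on Section \ref{criterion sec}. The two parts are combined in Section \ref{application sec}.

\section{Preliminaries}\label{prelim sec}

\subsection{Uniformly curved Banach spaces}

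Banach spaces may be real or complex. For a finite set $V$, let $\ell^2(V;\E)$ be the space of maps $\phi:V\to\E$ with the norm $\Vert\phi\Vert^2=\sum_v|\phi(v)|^2$. A real matrix $M$ indexed by $V$ defines an operator $M\otimes\id_\E$ on this space. The matrix is \emph{fully contractive} if $\Vert M\otimes\id_\E\Vert\leq1$ for every Banach space $\E$.

\begin{definition}
A \emph{modulus} is a non-decreasing function $\omega:(0,1]\to(0,1]$ with $\lim_{t\to0}\omega(t)=0$. We write $\mathcal E_\omega$ for the class of Banach spaces $\E$ such that $\Vert M\otimes\id_\E\Vert\leq\omega(t)$ for every $t\in(0,1]$ and every fully contractive matrix $M$ whose norm on $\ell^2(V)$ is at most $t$.
\end{definition}

Every uniformly curved space in the sense of Pisier \cite{Pis} belongs to some $\mathcal E_\omega$, and this is all that we use about such spaces. Hilbert spaces belong to $\mathcal E_\omega$ for $\omega(t)=t$. By complex interpolation \cite[Lemma 3.1]{Sal}, for $1<q<\infty$ every $L^q$ space belongs to $\mathcal E_\omega$ for
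\begin{equation}\label{Lq}
\omega(t)=t^\theta,\qquad \theta=\frac{2}{\max\{q,\frac q{q-1}\}} .
\end{equation}

\subsection{Partite complexes and angles}\label{partite subsec}

Throughout, $n\geq2$ and $I=\{0,\dots,n\}$ is the set of colors. A pure $n$-dimensional simplicial complex $X$ is \emph{partite} if its vertices are colored by $I$ so that each $n$-simplex has one vertex of each color. The $n$-simplices are called \emph{chambers}, and the \emph{type} of a simplex is its set of colors.

For $J\subsetneq I$, a \emph{$J$-residue} is the set of chambers that contain a given simplex of type $I\setminus J$. We say that $X$ has \emph{finite gallery connected links} if for every $J\subsetneq I$, every $J$-residue is finite, and any two of its chambers are joined by a sequence of chambers in which consecutive terms lie in a common $\{i\}$-residue with $i\in J$.

Let $\tau$ be a simplex of type $I\setminus\{i,j\}$ with $i\neq j$. Its link $X_\tau$ is a bipartite graph, whose edges correspond to the chambers of an $\{i,j\}$-residue $R$. On functions on $R$, let $Q_i$ and $Q_j$ be the averages over $\{i\}$-residues and $\{j\}$-residues, and let $Q_{ij}$ be the average over $R$. Put
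$$\lambda_\tau^\E=\max\bigl\{\Vert(Q_iQ_j-Q_{ij})\otimes\id_\E\Vert,\ \Vert(Q_jQ_i-Q_{ij})\otimes\id_\E\Vert\bigr\},$$
with norms taken on $\ell^2(R;\E)$. This is the cosine of the angle between the two projections in the sense of \cite{OppRobust}. As shown in \cite{OppZuk}, it equals the norm of the random walk on $X_\tau$ after the averages over the two sides have been removed. In particular, $\lambda^{\mathbb C}_\tau$ bounds the second eigenvalue of that walk.

The matrices $\frac12(Q_iQ_j-Q_{ij})$ and $\frac12(Q_jQ_i-Q_{ij})$ are fully contractive. Hence, for $0<\lambda\leq1$,
\begin{equation}\label{transfer}
\lambda^{\mathbb C}_\tau\leq\lambda\ \text{ and }\ \E\in\mathcal E_\omega\quad\Longrightarrow\quad\lambda_\tau^\E\leq2\omega(\lambda).
\end{equation}

\subsection{Large complexes}

Our only input from geometry is the following theorem.

\begin{theorem}[{\cite[Theorems 2.1, 4.1 and 14.1]{JS2}}]\label{JS}
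Let $Y$ be a finite connected $k$-large simplicial complex of dimension $n$, with universal cover $X$.
\begin{enumerate}
\item If $k\geq7$, then $X$ is contractible and its $1$-skeleton is Gromov hyperbolic, with a universal hyperbolicity constant.
\item There is $k(n)\geq7$ such that if $k\geq k(n)$, then $X$ is $\mathrm{CAT}(-1)$ when its simplices are made regular hyperbolic simplices of edge length $1$.
\end{enumerate}
\end{theorem}

\section{A vanishing criterion for partite complexes}\label{criterion sec}

Put $N=n+1$ and
$$\gamma_n=\frac1{5N^42^N}.$$
In this section $X$ is a partite $n$-dimensional complex with finite gallery connected links. A group $\Gamma$ acts on $X$ freely, cocompactly and preserving colors, and $\pi$ is an isometric representation of $\Gamma$ on $\E$. We assume that $\lambda_\tau^\E\leq\gamma_n$ for every $(n-2)$-simplex $\tau$, and write $\gamma=\gamma_n$.

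Let $W$ be the Banach space of equivariant maps $\phi$ from the chambers of $X$ to $\E$. Its norm is $\Vert\phi\Vert^2=\sum_\sigma|\phi(\sigma)|^2$, where $\sigma$ runs over representatives of the orbits of chambers. Following \cite{OppZuk}, for $J\subsetneq I$ let $Q_J:W\to W$ be the average over $J$-residues. We abbreviate $Q_i=Q_{\{i\}}$ and $Q_{ij}=Q_{\{i,j\}}$. These operators are projections, and $Q_JQ_K=Q_KQ_J=Q_J$ for $K\subseteq J$.

Since the action is free, $\Vert\phi\Vert^2=\sum_R\sum_{\sigma\in R}|\phi(\sigma)|^2$, where $R$ runs over representatives of the orbits of $J$-residues. Estimating on each residue separately, we get
\begin{equation}\label{angles}
\Vert Q_J\Vert\leq1,\qquad\Vert Q_iQ_j-Q_{ij}\Vert\leq\gamma,\qquad\Vert[Q_i,Q_j]\Vert\leq2\gamma\qquad(i\neq j).
\end{equation}

The next lemma is a variant of the angle criterion of \cite{OppRobust}.

\begin{lemma}\label{gap}
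For every non-empty $J\subsetneq I$ and every $\xi\in W$,
$$\Vert\xi-Q_J\xi\Vert\leq2N\max_{i\in J}\Vert\xi-Q_i\xi\Vert .$$
\end{lemma}

\begin{proof}
Write $a_i(\xi)=\Vert\xi-Q_i\xi\Vert$ and $a(\xi)=\max_{i\in J}a_i(\xi)$. For distinct $i,j\in J$ we have
$$\xi-Q_{ij}\xi=(\xi-Q_iQ_j\xi)+(Q_iQ_j-Q_{ij})(\xi-Q_{ij}\xi).$$
The first term on the right has norm at most $2a(\xi)$, so $\Vert\xi-Q_{ij}\xi\Vert\leq4a(\xi)$. The commutator $[Q_i,Q_j]$ vanishes on $\im Q_{ij}$, and therefore $\Vert[Q_i,Q_j]\xi\Vert\leq8\gamma a(\xi)$. It follows that
$$a_i(Q_i\xi)=0,\qquad a_j(Q_i\xi)\leq a_j(\xi)+8\gamma a(\xi).$$
In particular $a(Q_i\xi)\leq(1+8\gamma)a(\xi)$.

Let $S$ be the product of the $Q_i$, $i\in J$, in some order. As the factors are applied, each $a_i$ is set to zero once, and afterwards it increases at most $N$ times. Since $8\gamma N\leq\frac14$,
$$a(S\xi)\leq8\gamma N(1+8\gamma)^Na(\xi)\leq\tfrac12a(\xi).$$
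Also $\Vert\xi-S\xi\Vert\leq Na(\xi)$, by telescoping. Hence $S^m\xi$ converges to some $\xi_\infty$ with $a(\xi_\infty)=0$ and $\Vert\xi-\xi_\infty\Vert\leq2Na(\xi)$. By gallery connectedness, $\xi_\infty$ is constant on $J$-residues. Since $Q_JS=Q_J$, we conclude that $\xi_\infty=Q_J\xi_\infty=Q_J\xi$.
\end{proof}

\begin{theorem}\label{criterion}
Under the assumptions of this section, suppose that $X$ is contractible. Then $H^j(\Gamma,\pi)=0$ for $0<j<n$.
\end{theorem}

\begin{proof}
The cohomology of $\Gamma$ is computed by the equivariant simplicial cochains on $X$. Order the vertices of each simplex by color. For $\emptyset\neq\nu\subseteq I$, the equivariant functions on the simplices of type $\nu$ are identified with $W_\nu=\im Q_{I\setminus\nu}$.

Let $\Lambda$ be the exterior algebra on generators $e_i$, $i\in I$, with its standard basis $(e_\nu)_{\nu\subseteq I}$. Give $\Lambda\otimes W$ the norm $\Vert\sum e_\nu\otimes\phi_\nu\Vert=\max_\nu\Vert\phi_\nu\Vert$. The space of $j$-cochains is
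$$C^j=\bigoplus_{|\nu|=j+1}e_\nu\otimes W_\nu\subseteq\Lambda\otimes W,$$
and the differential is the restriction of $d=\sum_i(e_i\wedge\cdot)\otimes1$. Note that $\Vert d\Vert\leq N$.

Put $R_0=1$, $R_{i+1}=(1-Q_i)R_i$ and $B_i=Q_iR_i=R_i-R_{i+1}$ for $i\in I$. Let $\iota_i$ be the contraction dual to $e_i$, and let $h_0=\sum_i\iota_i\otimes B_i$. On $\Lambda\otimes W$ we have
\begin{equation}\label{koszul}
dh_0+h_0d=1\otimes\sum_iB_i=1-1\otimes R_N .
\end{equation}

Let $\varepsilon=N2^N\gamma=1/(5N^3)$. Each $B_i$ is a product of at most $N$ factors of the form $Q_j$ or $1-Q_j$, each of norm at most $2$. By \eqref{angles}, $\Vert[Q_l,B_i]\Vert\leq\varepsilon$ for all $l$ and $i$. If $\phi\in W_\nu$ and $l\notin\nu$, then $Q_l\phi=\phi$, so $(1-Q_l)R_l\phi=-[Q_l,R_l]\phi$. The same count of factors gives
\begin{equation}\label{RN}
\Vert R_N\phi\Vert\leq\varepsilon\Vert\phi\Vert\qquad(\phi\in W_\nu,\ \nu\neq I).
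\end{equation}

The operator $h_0$ need not preserve cochains, so we correct it. Let $\Pi$ act as $Q_{I\setminus\nu}$ on the component $e_\nu\otimes W$ for $\nu\neq\emptyset$, and put $h=\Pi h_0:C^j\to C^{j-1}$ for $j\geq1$. For $\phi\in C^j$ and $|\nu|=j$,
$$(h_0\phi)_\nu=\sum_{i\notin\nu}\pm\psi_i,\qquad\psi_i=B_i\phi_{\nu\cup\{i\}} .$$
Here $Q_i\psi_i=\psi_i$. For $l\notin\nu\cup\{i\}$ we have $Q_l\psi_i-\psi_i=[Q_l,B_i]\phi_{\nu\cup\{i\}}$, which has norm at most $\varepsilon\Vert\phi\Vert$. Lemma \ref{gap}, applied to each $\psi_i$ with $J=I\setminus\nu$, yields
\begin{equation}\label{correction}
\Vert h\phi-h_0\phi\Vert\leq2N^2\varepsilon\Vert\phi\Vert .
\end{equation}

Now let $0<j<n$ and let $L=dh+hd$, an operator on $C^j$. By \eqref{koszul}, \eqref{RN} and \eqref{correction},
$$\Vert1-L\Vert\leq\varepsilon+4N^3\varepsilon<1 .$$
The operator $L$ maps the closed subspace $Z^j$ of cocycles into the coboundaries, and in particular into $Z^j$. By the Neumann series, $L$ is invertible on $Z^j$. Thus $Z^j=LZ^j$ consists of coboundaries.
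\end{proof}

\section{Partite expanders without short cycles}\label{construction sec}

Fix $n\geq2$, $k\geq7$ and a prime $p$, and let $\F=\F_p$. For $i\in I$ let $A_i=\{x_i(t):t\in\F\}$ be a copy of the additive group of $\F$, and let $\Phi$ be the free product of the $A_i$. We call $x_i(t)$ a \emph{letter of color $i$}.

For $J\subseteq I$ let $\Phi_J$ be the subgroup generated by the $A_i$ with $i\in J$, and write $\Phi^i=\Phi_{I\setminus\{i\}}$. Let $r_J:\Phi\to\Phi_J$ be the retraction that kills the letters with colors outside $J$. For $\alpha\in\F^\times$ let $\sigma_{i,\alpha}$ be the automorphism of $\Phi$ that sends $x_i(t)$ to $x_i(\alpha t)$ and fixes the other letters.

\subsection{Functions indexed by trees}

A \emph{tree} will mean a finite rooted tree whose nodes are colored by $I$ so that adjacent nodes have different colors. Trees are taken up to isomorphism. We write $|T|$ for the number of nodes of $T$ and $\col(T)$ for its set of colors. The \emph{branches} of $T$ are the components $T_1,\dots,T_r$ left after deleting the root, rooted at the children of the root and listed with multiplicity.

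Let $x_i(t)$ act on the right on families $(z_T)$ of elements of $\F$ indexed by all trees. It adds $t\,z_{T_1}\cdots z_{T_r}$ to $z_T$ if the root of $T$ has color $i$, and it leaves the other coordinates unchanged. The roots of the branches of such a tree do not have color $i$, so this is an action of $A_i$. We obtain an action of $\Phi$.

Let $y_T(g)$ be the $T$-coordinate of $0\cdot g$. Thus $y_T(1)=0$ and
\begin{equation}\label{recursion}
y_T(gx_i(t))=\begin{cases}y_T(g)+t\,y_{T_1}(g)\cdots y_{T_r}(g)&\text{if the root of $T$ has color $i$,}\\ y_T(g)&\text{otherwise.}\end{cases}
\end{equation}
By induction on $m$, for $g=x_{j_1}(t_1)\cdots x_{j_m}(t_m)$ we have
\begin{equation}\label{explicit}
y_T(g)=\sum_f\prod_{u\in T}t_{f(u)} .
\end{equation}
The sum is over all maps $f$ from the nodes of $T$ to $\{1,\dots,m\}$ such that $j_{f(u)}$ is the color of $u$ for every node $u$, and $f(u')<f(u)$ whenever $u'$ is a child of $u$.

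\begin{lemma}\label{identities}
Let $T$ be a tree and $g,h\in\Phi$.
\begin{enumerate}
\item If the root of $T$ has color $i$ and $h\in\Phi^i$, then $y_T(gh)=y_T(g)$.
\item We have $y_T(r_Jg)=y_T(g)$ if $\col(T)\subseteq J$, and $y_T(r_Jg)=0$ otherwise.
\item If $T$ has $e$ nodes of color $i$, then $y_T(\sigma_{i,\alpha}g)=\alpha^ey_T(g)$.
\item We have
$$y_T(gh)=y_T(g)+\sum_Uy_U(h)\prod_Sy_S(g).$$
Here $U$ runs over the connected subtrees that contain the root, and $S$ runs over the components of $T\setminus U$, each rooted at its node closest to the root of $T$.
\item Let $u,u'$ be adjacent nodes. Let $T^u,T^{u'}$ be the tree $T$ re-rooted at $u,u'$. Let $S,S'$ be the components obtained by deleting the edge $uu'$, rooted at $u,u'$. Then $y_{T^u}+y_{T^{u'}}=y_Sy_{S'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{recursion}, and (2) and (3) follow from \eqref{explicit}. For (4), concatenate words for $g$ and $h$, and sort the maps $f$ in \eqref{explicit} by the set of nodes sent to letters of $h$. This set is either empty or a connected subtree containing the root. For (5), expand $y_Sy_{S'}$ by \eqref{explicit}. Since $u$ and $u'$ have different colors, $f(u)\neq f(u')$ in every term. The terms with $f(u')<f(u)$ sum to $y_{T^u}$, and the others sum to $y_{T^{u'}}$.
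\end{proof}

\subsection{The group and its coset complex}

Define integers $c_1<\dots<c_{n+1}$ by
$$c_1=1,\qquad c_j=(c_{j-1}+1)^k\quad(2\leq j\leq n),$$
and by choosing any $c_{n+1}\geq(c_n+1)^k$. These numbers do not depend on $p$.

\begin{definition}
A tree is \emph{admissible} if each of its connected subtrees $U$ satisfies $|U|\leq c_{|\col(U)|}$. The set of admissible trees is denoted by $\cT$.
\end{definition}

The set $\cT$ is finite, and it is closed under re-rooting and under passing to connected subtrees. Let $y=(y_T)_{T\in\cT}:\Phi\to\F^\cT$. By Lemma \ref{identities}(4), $y(gh)$ depends only on $y(g)$ and $y(h)$. Hence the relation $y(g)=y(g')$ is a congruence on $\Phi$. Let $P$ be the quotient group. The map $y$ descends to an injection of $P$ into $\F^\cT$, so $|P|\leq p^{|\cT|}$.

Each $A_i$ embeds in $P$, as the tree with one node of color $i$ shows. Let $P_J$ and $P^i$ be the images of $\Phi_J$ and $\Phi^i$ in $P$. By Lemma \ref{identities}(2) and (3), the maps $r_J$ and $\sigma_{i,\alpha}$ descend to $P$. The automorphisms $\sigma_{i,\alpha}$ preserve every $P_J$. Since $r_Jr_K=r_{J\cap K}$, we have
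\begin{equation}\label{intersection}
P_J\cap P_K=P_{J\cap K}.
\end{equation}

\begin{definition}
Let $Y$ be the simplicial complex whose vertices of color $i$ are the cosets $gP^i$, and whose simplices are the sets of vertices with non-empty intersection.
\end{definition}

The group $P$ acts on $Y$ from the left. By \eqref{intersection}, the simplices of type $\nu$ correspond to the cosets of $P_{I\setminus\nu}$. In particular the chambers correspond to the elements of $P$, and the $J$-residues are the cosets of $P_J$. Therefore $Y$ is a finite connected partite complex of dimension $n$ with finite gallery connected links.

\begin{lemma}\label{flag}
The complex $Y$ is flag.
\end{lemma}

\begin{proof}
Consider pairwise intersecting vertices $v_1,\dots,v_s,v$. By induction we may assume that $v_1,\dots,v_s$ have a common element, and after translating, that $v_l=P^{i_l}$ for all $l$. Let $v$ have color $i$.

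For each $l$, choose $g_l\in v\cap P^{i_l}$, so that $v=g_lP^i$. The retraction $r_{I\setminus\{i_l\}}$ fixes $g_l$ and maps $P^i$ into itself. Hence it maps $v$ into itself. The composition of these $s$ retractions therefore maps $v$ into $v\cap P^{i_1}\cap\dots\cap P^{i_s}$, and this set is non-empty.
\end{proof}

The next lemma says that if two vertices do not lie in a common simplex, then a single admissible tree witnesses this.

\begin{lemma}\label{separation}
Let $a,b\in I$, possibly equal, and let $g\in P\setminus P^aP^b$. Then there is $T\in\cT$ with root of color $b$ such that $a\in\col(T)$ and $y_T(g)\neq0$.
\end{lemma}

\begin{proof}
Suppose there is no such tree. Put $h=r_{I\setminus\{a\}}(g)\in P^a$ and $z=h^{-1}g$. We will show that $z\in P^b$, which is a contradiction.

By our assumption and Lemma \ref{identities}(2), $y_T(hz)=y_T(h)$ for every $T\in\cT$ with root of color $b$. Expand the left side by Lemma \ref{identities}(4). The term $U=T$ is $y_T(z)$, and every other $U$ is a smaller admissible tree with root of color $b$. By induction on $|T|$, we get $y_T(z)=0$ for every $T\in\cT$ with root of color $b$.

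We claim that $y_T(z)=0$ for every $T\in\cT$ with $b\in\col(T)$, and we again use induction on $|T|$. In Lemma \ref{identities}(5), one of $S,S'$ contains the color $b$, so $y_S(z)y_{S'}(z)=0$ by the inductive hypothesis. Thus moving the root across an edge only changes the sign of $y_T(z)$. Moving the root to a node of color $b$ proves the claim.

The claim and Lemma \ref{identities}(2) give $y(z)=y(r_{I\setminus\{b\}}z)$. Hence $z\in P^b$.
\end{proof}

\subsection{Absence of short cycles}

Two vertices of $Y$ are \emph{disjoint} if they are disjoint as subsets of $P$. This means that they are neither equal nor adjacent.

\begin{proposition}\label{path}
Let $2\leq m\leq k$, and let $v_0,\dots,v_m$ be an edge path in $Y$ such that $v_{s-1}$ and $v_{s+1}$ are disjoint for $1\leq s\leq m-1$. Then $v_0$ and $v_m$ are disjoint.
\end{proposition}

\begin{proof}
Let $i_s$ be the color of $v_s$, so that $i_s\neq i_{s+1}$. Choose $w_s\in v_s\cap v_{s+1}$ for $0\leq s\leq m-1$, and translate so that $w_0=1$. For $1\leq s\leq m-1$, the element $g_s=w_{s-1}^{-1}w_s$ lies in $P^{i_s}$, and the hypothesis says that
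\begin{equation}\label{corner}
g_s\notin P^{i_{s-1}}P^{i_{s+1}} .
\end{equation}
Fix a word for $g_s$ with no letter of color $i_s$. From now on we regard $g_s$ and $w_s=g_1\cdots g_s$ as words, and as elements of $\Phi$. Put $Z_s=w_s\Phi^{i_s}\subseteq\Phi$. For $s\geq1$ we also have $Z_s=w_{s-1}\Phi^{i_s}$.

\smallskip\noindent\emph{Step 1: grafting.}
For $1\leq s\leq m-1$ we construct trees $S_s$ and $T_s$ with the following properties.
\begin{enumerate}
\item[(a)] The tree $S_s$ is admissible, its root has color $i_{s+1}$, and it contains the color $i_{s-1}$ but not the color $i_s$.
\item[(b)] $T_1=S_1$. For $s\geq2$, the tree $T_s$ is obtained from $S_s$ by attaching to every node of color $i_{s-1}$, as a new child, the root of a separate copy of $T_{s-1}$.
\item[(c)] $y_{T_s}(w_s)\neq0$, and $y_{T_s}$ vanishes on $Z_0\cup\dots\cup Z_{s-1}$.
\end{enumerate}
In (b), the root of $T_{s-1}$ has color $i_s\neq i_{s-1}$, so $T_s$ is properly colored.

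For $s=1$, let $S_1$ be given by \eqref{corner} and Lemma \ref{separation}. It does not contain the color $i_1$, because $g_1\in\Phi^{i_1}$ and $y_{S_1}(g_1)\neq0$. The function $y_{S_1}$ vanishes on $Z_0=\Phi^{i_0}$, because $S_1$ contains the color $i_0$.

Let $s\geq2$, and write $\varphi=y_{T_{s-1}}$. By (c) and Lemma \ref{identities}(1), the function $\varphi$ vanishes on $Z_0\cup\dots\cup Z_{s-2}$ and is equal to a constant $\alpha\neq0$ on $Z_s$.

For a word $w$, define a word $\Theta(w)$ as follows. Delete the letters of color $i_s$. Replace each letter $x_{i_{s-1}}(t)$ by $x_{i_{s-1}}(t\varphi(w'))$, where $w'$ is the part of $w$ that precedes this letter. Keep the other letters. For a tree $S$ without the color $i_s$, let $S^*$ be the result of attaching copies of $T_{s-1}$ to $S$ as in (b). Then
\begin{equation}\label{graft}
y_{S^*}(w)=y_S(\Theta(w)).
\end{equation}
This follows from \eqref{recursion} by induction on the length of $w$, for all such $S$ at once. Indeed, if $S$ has branches $B_1,\dots,B_r$, then the branches of $S^*$ are $B_1^*,\dots,B_r^*$, together with one copy of $T_{s-1}$ when the root has color $i_{s-1}$.

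Let $0\leq l\leq s-1$. Write an element of $Z_l$ as a word $w=g_1\cdots g_lg'$, where $g'$ has no letter of color $i_l$. Each letter of the block $g_e$ is preceded by an element of $Z_e$, and each letter of $g'$ is preceded by an element of $Z_l$. Now $\varphi$ vanishes on $Z_e$ for $e\leq s-2$, and the blocks that correspond to $Z_{s-1}$ have no letter of color $i_{s-1}$. So every letter of color $i_{s-1}$ in $\Theta(w)$ is trivial, and
\begin{equation}\label{old}
\Theta(w)\in\Phi^{i_{s-1}} .
\end{equation}
On the other hand, each letter of the last block of $w_s=w_{s-1}g_s$ is preceded by an element of $Z_s$. Hence
$$\Theta(w_s)=\Theta(w_{s-1})\,\sigma_{i_{s-1},\alpha}(g_s).$$
The first factor lies in $\Phi^{i_{s-1}}$ by \eqref{old}. By \eqref{corner}, the image of $\Theta(w_s)$ in $P$ therefore lies outside $P^{i_{s-1}}P^{i_{s+1}}$.

Lemma \ref{separation} now gives an admissible tree $S_s$ that has a root of color $i_{s+1}$, contains the color $i_{s-1}$, and satisfies $y_{S_s}(\Theta(w_s))\neq0$. It does not contain the color $i_s$, because $\Theta(w_s)\in\Phi^{i_s}$. Put $T_s=S_s^*$. Property (c) follows from \eqref{graft}, \eqref{old} and the fact that $y_{S_s}$ vanishes on $\Phi^{i_{s-1}}$.

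\smallskip\noindent\emph{Step 2: the tree $T=T_{m-1}$ is admissible.}
The nodes of $T$ are partitioned into copies of the trees $S_s$, which we call \emph{pieces of level $s$}. Every edge between two pieces joins a node of color $i_{s-1}$ in a piece of level $s$ to the root, of color $i_s$, of a piece of level $s-1$. Consequently:
\begin{itemize}
\item[($*$)] every edge that leaves a piece of level $s$, upwards or downwards, ends at a node of color $i_s$, and this color does not occur in the piece.
\end{itemize}

Let $U$ be a connected subtree of $T$ with $j$ colors. If $U$ lies in one piece, then $|U|\leq c_j$ by (a). Otherwise $j\geq2$, and $U$ contains an edge leaving each piece that it meets. By ($*$), the intersection of $U$ with such a piece is a connected subtree with at most $j-1$ colors. It therefore has at most $c_{j-1}$ nodes. Each of these nodes carries at most one piece of the level below, and there are at most $m-1$ levels. Hence
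$$|U|\leq c_{j-1}+c_{j-1}^2+\dots+c_{j-1}^{m-1}\leq(c_{j-1}+1)^k\leq c_j .$$

\smallskip\noindent\emph{Step 3: conclusion.}
By Step 2, $y_T$ is a function on $P$. By (c), it vanishes on $v_0=P^{i_0}$ and does not vanish at $w_{m-1}$. The root of $T$ has color $i_m$, so $y_T$ is constant on $v_m=w_{m-1}P^{i_m}$. Thus $v_0$ and $v_m$ are disjoint.
\end{proof}

\begin{corollary}\label{large}
The complex $Y$ is $k$-large.
\end{corollary}

\begin{proof}
It is flag by Lemma \ref{flag}. If $v_0,\dots,v_{\ell-1}$ were an induced cycle with $4\leq\ell<k$, then Proposition \ref{path} with $m=\ell-1$ would show that the adjacent vertices $v_0$ and $v_{\ell-1}$ are disjoint.
\end{proof}

\subsection{Expansion of the one-dimensional links}

For a unitary representation $\rho$ of a finite group and a subgroup $A$, let $\rho(A)$ be the average of $\rho$ over $A$. This is the orthogonal projection onto the $A$-invariant vectors. The proof of the next lemma combines a Jacobian argument with the multiplicity trick of Sarnak and Xue \cite{SX}.

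\begin{lemma}\label{nilpotent}
For every $c\geq1$ there are $C,\delta>0$ with the following property. Let $p>c$ be a prime, and let $\mathfrak n$ be an algebra of matrices over $\F_p$ with $\mathfrak n^{c+1}=0$. Let $G\leq1+\mathfrak n$ be generated by two subgroups $A,B$ of order $p$. Then
$$\Vert\rho(A)\rho(B)\Vert\leq Cp^{-\delta}$$
for every non-trivial irreducible unitary representation $\rho$ of $G$.
\end{lemma}

\begin{proof}
Since $p>c$, the exponential is a bijection from $\mathfrak n$ to $1+\mathfrak n$. Write $A=\exp(\F_pa)$ and $B=\exp(\F_pb)$. Let $\mathfrak g$ be the Lie algebra generated by $a$ and $b$. Its dimension $D$ is at most $D_0=2^{c+1}$. By the Baker--Campbell--Hausdorff formula, $G\subseteq\exp\mathfrak g$, so $|G|\leq p^D$.

Let $V_0$ be the span of $a$ and $b$, and let $V_{r+1}$ be the span of the conjugates of $V_r$ by elements of $A\cup B$. This is an increasing chain of subspaces of $\mathfrak g$, and it is stationary from $V_D$ on. For $v\in V_D$, the polynomial
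$$\exp(ta)\,v\exp(-ta)=\sum_{r<c}\frac{t^r}{r!}(\ad a)^rv$$
has degree less than $p$ and takes its values in $V_D$. Hence $V_D$ is invariant under $\ad a$, and likewise under $\ad b$. So $V_D=\mathfrak g$. We can therefore choose a basis $g_lz_lg_l^{-1}$, $1\leq l\leq D$, of $\mathfrak g$, where $z_l\in\{a,b\}$ and $g_l$ is a product of at most $D$ elements of $A\cup B$.

Put $M=D_0(2D_0+1)$ and
$$\Psi(t_1,\dots,t_{2M})=\exp(t_1a)\exp(t_2b)\cdots\exp(t_{2M-1}a)\exp(t_{2M}b).$$
The entries of $\Psi$ are polynomials of degree at most $c$. The word $\prod_lg_l\exp(0\cdot z_l)g_l^{-1}$ has at most $M$ letters from $A\cup B$. After inserting trivial letters, it is the word $\Psi(t^0)$ for some $t^0\in\F_p^{2M}$. At $t^0$, the partial derivatives of $\Psi$ in the $D$ variables that correspond to the letters $\exp(0\cdot z_l)$ are the matrices $g_lz_lg_l^{-1}$.

Choose a linear map $\kappa$ from the space of matrices to $\F_p^D$ that is injective on $\mathfrak g$. Let $\Jac$ be the Jacobian determinant of $\kappa\circ\Psi$ in these $D$ variables. It is a polynomial of degree at most $cD$, and $\Jac(t^0)\neq0$.

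Let $\mu$ be the distribution of $\Psi(t)$ for a uniformly random $t\in\F_p^{2M}$. Write $\mu=\mu'+\mu''$, according to whether $\Jac(t)\neq0$ or $\Jac(t)=0$. By the Schwartz--Zippel lemma, $\mu''$ has mass at most $cD/p$. By B\'ezout's theorem, a system of $D$ equations of degree at most $c$ in $D$ unknowns has at most $c^D$ solutions with non-zero Jacobian. Fixing the other $2M-D$ variables, we obtain
$$\mu'(g)\leq c^Dp^{-D}\leq\frac{c^D}{|G|}\qquad(g\in G).$$

If $\rho$ is a non-trivial character, then it is non-trivial on $A$ or on $B$, and $\rho(A)\rho(B)=0$. Otherwise $\dim\rho\geq p$, because $G$ is a $p$-group. The Plancherel formula then gives
$$p\,\Vert\rho(\mu')\Vert^2\leq|G|\sum_g\mu'(g)^2\leq c^D .$$
Since $\rho(\mu)=(\rho(A)\rho(B))^M$, it follows that
$$\Vert\rho(A)\rho(B)\Vert^{2M}=\Vert(\rho(B)\rho(A)\rho(B))^M\Vert\leq\Vert\rho(\mu)\Vert\leq\Bigl(\frac{c^{D_0}}p\Bigr)^{1/2}+\frac{cD_0}p .$$
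This proves the lemma with $\delta=1/(4M)$.
\end{proof}

\begin{theorem}\label{complex thm}
The complex $Y$ is a finite, connected, $k$-large, partite complex of dimension $n$ with finite gallery connected links. There are $C,\delta>0$, depending only on $k$, such that for $p>c_2=2^k$ every $(n-2)$-simplex $\tau$ of $Y$ satisfies
$$\lambda^{\mathbb C}_\tau\leq Cp^{-\delta}.$$
\end{theorem}

\begin{proof}
In view of Corollary \ref{large}, only the estimate remains to be proved. Let $\tau$ have type $I\setminus\{i,j\}$, and put $G=P_{\{i,j\}}$. For $0\leq e\leq c_2$, let $V_e$ be the space of $\F$-valued functions on $G$ spanned by the products $y_{T_1}\cdots y_{T_r}$, $r\geq0$, where the $T_l$ are admissible trees with colors in $\{i,j\}$ and $\sum|T_l|\leq e$. Put $V_{-1}=0$.

By \eqref{recursion}, right translation by $A_i$ or $A_j$ preserves each $V_e$ and acts trivially on $V_e/V_{e-1}$. The action of $G$ on $V_{c_2}$ is faithful, because the admissible trees with colors in $\{i,j\}$ have at most $c_2$ nodes and their functions separate the points of $G$. Thus $G$ embeds in $1+\mathfrak n$, where $\mathfrak n$ is the algebra of operators on $V_{c_2}$ that map each $V_e$ into $V_{e-1}$. We have $\mathfrak n^{c_2+1}=0$.

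The residue of $\tau$ is a coset of $G$. On it, $Q_i$, $Q_j$ and $Q_{ij}$ are the averages of the right regular representation over $A_i$, $A_j$ and $G$. Decompose this representation into irreducibles. On the trivial representation, $Q_iQ_j-Q_{ij}$ and $Q_jQ_i-Q_{ij}$ vanish. On the others $Q_{ij}=0$, and Lemma \ref{nilpotent} applies.
\end{proof}

\begin{corollary}\label{hdx}
Let $\lambda>0$, and fix a prime $p$ that is large enough in terms of $n$, $k$ and $\lambda$. As $c_{n+1}\to\infty$, the complexes $Y$ have bounded degree and unbounded size. In each of them, the complex and all its links of positive dimension are one-sided $\lambda$-spectral expanders.
\end{corollary}

\begin{proof}
By Lemma \ref{identities}(2), the group $P^i$ is determined by the admissible trees without the color $i$. These do not depend on $c_{n+1}$, so the degrees are bounded.

Suppose that $m(n+1)\leq c_{n+1}$. Let $T$ be the path whose colors, read from the leaf to the root, are $0,1,\dots,n$ repeated $m$ times. A connected subtree of $T$ with $j\leq n$ colors has $j\leq c_j$ nodes, so $T$ is admissible. By \eqref{explicit}, $y_T$ takes the value $1$ at $(x_0(1)\cdots x_n(1))^m$ and vanishes on all shorter words. Thus $P$ has an element of word length $m(n+1)$, and $|P|\to\infty$.

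Finally, we use the trickling down theorem \cite{OppTrickle}. Suppose that a finite pure $n$-dimensional complex and all its links of positive dimension are connected, and that its one-dimensional links have second eigenvalue at most $\lambda'<\frac1n$. Then the weighted random walks on the $1$-skeleta of the complex and of all these links have second eigenvalue at most $\lambda'/(1-(n-1)\lambda')$. By Theorem \ref{complex thm} we may take $\lambda'=Cp^{-\delta}$.
\end{proof}

This proves Theorem \ref{complex intro}.

\section{Application to hyperbolic groups}\label{application sec}

Fix $n\geq2$. Take $k=k(n)$ as in Theorem \ref{JS} and $c_{n+1}=(c_n+1)^k$. For a prime $p$, let $Y_p$ be the complex of Section \ref{construction sec}. Let $X_p$ be its universal cover and let $\Gamma_p=\pi_1(Y_p)$. With $C,\delta$ as in Theorem \ref{complex thm}, put $\lambda_p=Cp^{-\delta}$.

\begin{theorem}\label{main}
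Let $\omega$ be a modulus and let $\beta\geq1$. Let $p>\max\{2^k,n+1\}$ be a prime such that $\lambda_p\leq1$ and
\begin{equation}\label{condition}
2\beta\,\omega(\lambda_p)\leq\gamma_n .
\end{equation}
These conditions hold for all large $p$. Then:
\begin{enumerate}
\item The complex $Y_p$ is locally $\mathrm{CAT}(-1)$. The group $\Gamma_p$ is torsion-free, non-elementary hyperbolic and of cohomological dimension $n$, and $H^n(\Gamma_p,\mathbb C)\neq0$.
\item Let $\Gamma$ be a finite index subgroup of $\Gamma_p$, and let $\pi$ be a representation of $\Gamma$ on a space $\E\in\mathcal E_\omega$ with $\sup_g\Vert\pi(g)\Vert\leq\beta$. Then $H^j(\Gamma,\pi)=0$ for $0<j<n$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorems \ref{complex thm} and \ref{JS}, the complex $X_p$ is contractible and $\mathrm{CAT}(-1)$. Hence $\Gamma_p$ is hyperbolic and has the finite $n$-dimensional classifying space $Y_p$. In particular it is torsion-free.

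The complex $Y_p$ has $|P|$ chambers and $(n+1)|P|/p<|P|$ simplices of dimension $n-1$. So the last coboundary map of $Y_p$ is not surjective, and $H^n(\Gamma_p,\mathbb C)\neq0$. Thus the cohomological dimension is $n\geq2$, and $\Gamma_p$ is non-elementary. This proves (1).

The coloring of $Y_p$ lifts to $X_p$, and the two complexes have the same links. The group $\Gamma$ acts on $X_p$ freely, cocompactly and preserving colors. Let $\E'$ be the space $\E$ with the norm $|x|'=\sup_g|\pi(g)x|$. Then $\pi$ is isometric on $\E'$, and $|x|\leq|x|'\leq\beta|x|$. By Theorem \ref{complex thm}, \eqref{transfer} and \eqref{condition}, every $(n-2)$-simplex $\tau$ satisfies
$$\lambda^{\E'}_\tau\leq\beta\lambda^\E_\tau\leq2\beta\,\omega(\lambda_p)\leq\gamma_n .$$
Part (2) now follows from Theorem \ref{criterion}.
\end{proof}

Theorem \ref{main intro} follows by taking $\beta=1$ and a modulus $\omega$ with $\omega(t)\geq t$ and $\E\in\mathcal E_\omega$. The class $\mathcal E_\omega$ then contains $\E$ and all Hilbert spaces.

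\begin{proof}[Proof of Corollary \ref{confdim intro}]
For large $p$ we have $\lambda_p\leq p^{-\delta/2}$. Put $a=\delta/\log(2/\gamma_n)$. If $\max\{q,\frac q{q-1}\}\leq a\log p$, then the exponent $\theta$ in \eqref{Lq} satisfies $2\lambda_p^\theta\leq\gamma_n$. So (1) follows from Theorem \ref{main}.

By Bourdon \cite{Bou}, a non-elementary hyperbolic group has a proper affine isometric action on $\ell^q$ whenever $q\geq1$ exceeds the Ahlfors regular conformal dimension of its boundary. Such an action gives a non-zero class in $H^1$. Hence (1) implies the lower bound in (2).

For the upper bound, the $1$-skeleton of $X_p$ has a hyperbolicity constant that does not depend on $p$. Its boundary therefore carries a visual metric with a parameter $\epsilon_0>0$ that does not depend on $p$. By Coornaert \cite{Coo}, this metric is Ahlfors regular of dimension $\eta/\epsilon_0$, where $\eta$ is the exponential growth rate of balls. The vertex degrees are at most $(n+1)|P|\leq(n+1)p^{|\cT|}$, and $|\cT|$ depends only on $n$. Hence $\eta\leq\log(n+1)+|\cT|\log p$, which gives the upper bound.
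\end{proof}

\begin{remark}
For large $p$, Theorem \ref{main} with trivial coefficients shows that every finite connected cover of the negatively curved complex $Y_p$ has the rational homology of a wedge of $n$-spheres. Also, a finitely presented group whose second cohomology vanishes for all unitary representations is stable with respect to the Frobenius norm \cite{DGLT}. So for $n\geq3$ and large $p$, the groups $\Gamma_p$ and their finite index subgroups are Frobenius stable.
\end{remark}

\begin{remark}
We do not know whether the groups $\Gamma_p$ are residually finite. We also do not know whether Theorem \ref{main intro} holds for every super-reflexive space $\E$. Uniform curvedness is used only in \eqref{transfer}.
\end{remark}

\end{document}
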